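# Subgroups of exponential index in mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal M_{g,n}$ be the mapping class group of a surface of genus $g$ with $n$ boundary components. We prove that, for $g$ large, every subgroup of index at most $g^{g/4000}$ comes from a finite regular cover of the unit tangent bundle. It preserves the cover, and it contains the commutator subgroup of the group that acts trivially on the cover. It follows that, for $g$ large, the third smallest index of a proper subgroup is $2^g(2^g-1)$, and that $\mathcal M_{g,1}$ has exactly nine conjugacy classes of proper subgroups of index less than $(3^{2g}-1)/2$.

## 0. Introduction and statement of results

Let $\mathcal M_{g,n}$ be the mapping class group of a compact oriented surface $\Sigma_{g,n}$ of genus $g$ with $n$ boundary components, the boundary being fixed pointwise. This group is residually finite [Gr], but its finite index subgroups are poorly understood. For instance, Ivanov's question whether they are all congruence subgroups [Iv] is open for $g\ge3$.

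Set $N_g^\pm=2^{g-1}(2^g\pm1)$. Improving a linear bound of Paris [Pa], Berrick, Gebhardt and Paris [BGP] proved that for $g\ge3$ the two smallest indices of proper subgroups are $N_g^-$ and $N_g^+$. These are attained only by the conjugates of the stabilizers $\mathcal O^-_{g,n}$ and $\mathcal O^+_{g,n}$ of an odd and an even spin structure on the closed surface. For $g\geq4$ they showed that every other proper subgroup has index at least $5N_{g-1}^-$, which is about $\frac54N_g^-$. The smallest nontrivial quotient has since been determined [KP, Ko]. As far as we know, however, subgroups have not been classified in any larger range of indices. Since each finite group $G$ gives an action of degree about $|G|^{2g}$, on the $G$-covers of the surface, we are led to the following question.

*What are the subgroups of $\mathcal M_{g,n}$ whose index is at most exponential in $g$?*

Spin structures show that the answer must involve the unit tangent bundle $U\Sigma$ of $\Sigma=\Sigma_{g,n}$. Assume $n\ge1$; subgroups of $\mathcal M_{g,0}$ are treated by taking their preimages in $\mathcal M_{g,1}$. Let $\Pi=\pi_1(U\Sigma)$, and let $K$ be a normal subgroup of $\Pi$. Two paths in $U\Sigma$ with the same endpoints are *congruent modulo $K$* if the loop that they form lies in $K$. We set

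$$\mathcal N(K)=\{f\in\mathcal M_{g,n}\mid f(K)=K\},$$

and we let $\mathcal M(K)\le\mathcal N(K)$ consist of those $f$ that preserve the congruence class of every path with endpoints over $\partial\Sigma$. For $n=1$, the group $\mathcal M(K)$ is the kernel of $\mathcal N(K)\to\operatorname{Aut}(\Pi/K)$. Our answer holds well beyond the exponential range.

**Theorem 0.1.** *Let $g$ be sufficiently large and $n\ge1$. For every subgroup $H$ of $\mathcal M_{g,n}$ of index at most $g^{g/4000}$, there is a normal subgroup $K$ of finite index in $\Pi$ such that*
$$[\mathcal M(K),\mathcal M(K)]\le H\le\mathcal N(K).$$

This is the case $k=\lfloor g/300\rfloor$ of our main result, which also bounds the degree of the cover.

**Theorem 0.2.** *Let $k\ge100$ be an integer, $g\ge300k$ and $n\ge1$. Let $H$ be a subgroup of $\mathcal M_{g,n}$ of index $m\le k^{k/10}$. Then there is a normal subgroup $K$ of finite index in $\Pi$ such that*
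$$[\mathcal M(K),\mathcal M(K)]\le H\le\mathcal N(K)\qquad\text{and}\qquad |\Pi/K|^{2g-81k}\le[\mathcal M_{g,n}:\mathcal N(K)]\le m .$$

In particular, every maximal subgroup in this range is of the form $\mathcal N(K)$. If $m\le C^g$ for a fixed $C$, we may take $k=o(g)$, and then $|\Pi/K|\le\sqrt C$ for $g$ large. The first cases give a complete list of subgroups up to index about $9^g/2$, where [BGP] reaches about $\frac58\,4^g$.

**Theorem 0.3.** *Let $g\ge10^{3000}$.*

1. *For every $n\ge0$, a proper subgroup of $\mathcal M_{g,n}$ that is not conjugate to $\mathcal O^-_{g,n}$ or $\mathcal O^+_{g,n}$ has index at least $2N_g^-$. This bound is attained.*
2. *For $n\le1$, the proper subgroups of $\mathcal M_{g,n}$ of index less than $(3^{2g}-1)/2$ have index*
$$d\,N_g^-,\qquad d\,N_g^+\qquad\text{or}\qquad d\,(2^{2g}-1),\qquad\text{with } d\in\{1,2,4\}.$$
*Each of these nine numbers is the index of exactly one conjugacy class, except that $4(2^{2g}-1)$ does not occur when $n=0$ and $g$ is even. The index $(3^{2g}-1)/2$ does occur.*

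**Remark.** We have not optimized the constants, and in small genus [BGP] remains the best result. Theorem 0.1 stops short of the congruence subgroup property in its range, since we do not prove that the finite abelian quotients of $\mathcal M(K)$ are congruence quotients. For some small covers the abelianizations are known [Ha2, Sa, Zh].

Our model is the description of subgroups of small index in symmetric groups [DM, §5.2]. The first step adapts Bochert's argument [Bo], in which two permutations whose supports share one point have a 3-cycle as commutator. The graphs that replace sets of letters come from the disordered arcs of Harr, Vistrup and Wahl [HVW]. Finding handles with trivial monodromy by pigeonhole is an idea used for finite covers by Dunfield and Thurston [DT] and by Putman [Pu]. Our admissible curves are modelled on those of a framing [CS]. The proof uses neither computers nor the classification of finite simple groups.

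Part I collects the topological tools (Section 1) and the counting arguments (Section 2). In Part II we attach to $H$ a set of admissible curves (Section 3) and show that they fill large subsurfaces (Section 4). We construct $K$ in Section 5 and prove Theorem 0.2 in Section 6. Theorem 0.3 is proved in Section 7.

# Part I. Preliminaries

## 1. Curves, framings and pushing maps

We write $\mathcal M=\mathcal M_{g,n}$, with $n\ge1$. Curves and arcs are smooth and embedded, and curves are closed. If $V$ is a subsurface, $\mathcal M(V)$ is the group of classes supported in $V$, and $V-Z$ is $V$ cut along $Z$. We use the change of coordinates principle [FM, §1.3] freely. A *chain* is a sequence of curves in which consecutive terms meet once and the others are disjoint. If $a$ and $b$ meet once, their Dehn twists satisfy

$$T_aT_bT_a=T_bT_aT_b,\qquad T_b^{\pm1}(a)=T_a^{\mp1}(b).\tag{1.1}$$

A *block* is a connected subsurface with one boundary component, disjoint from the ambient boundary. Given an open interval $I\subset\partial V$, a *tether* of a block $S\subset V$ is an arc from $I$ to $\partial S$ that is otherwise disjoint from $S$. Isotopies may slide its foot along $I$.

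**Lemma 1.1.** *Let $V$ be a connected surface with boundary, of genus at least $2h+1$. Let $\mathcal F$ be a collection of blocks of genus at most $h$ such that every block of genus $h$ in $V$ contains a member of $\mathcal F$. Then any two tethered members are joined by a sequence of tethered members in which consecutive terms are disjoint up to isotopy.*

**Proof.** By [Pu, Theorem D], the complex of tethered blocks of genus $h$ in a surface of genus $s$ is $\frac{s-2h-1}{h+1}$-connected. So it is connected here. Enlarge the two members to tethered blocks of genus $h$ and join these by a path. Choose a member in each intermediate block, prolonging the tether. ∎

Let $z$ be the class of the fibre of a unit tangent bundle. It is central, so conjugation by a path in the surface makes sense without choosing a lift. We write $\vec c$ for the tangent lift of an oriented curve or arc $c$. The twist $T_c$ changes a path in $U\Sigma$ by inserting $\vec c^{\,\pm1}$ at each crossing with $c$. Hence $T_c\in\mathcal M(K)$ whenever $\vec c\in K$.

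A *framing* of a connected surface $V$ with boundary is a homomorphism $w:\pi_1(UV)\to\mathbb Z$ with $w(z)=1$. Equivalently, it is the winding number relative to a nonvanishing vector field [HJ]. We set $L_V=\ker w$, so that $\pi_1(UV)=L_V\times\langle z\rangle$. A curve $c$ is *null* if it is nonseparating in $V$ and $w(\vec c)=0$.

**Lemma 1.2.** *Let $V$ be framed and of genus $s\ge3$.*

1. *The lifts of the null curves normally generate $L_V$.*
2. *Every null curve begins a chain of $2s-4$ null curves with connected complement.*
3. *Every nonseparating curve meets some null curve exactly once.*

**Proof.** If $a$ and $b$ meet once, twisting $b$ about $a$ changes its winding number by $\pm w(\vec a)$. So, by the Euclidean algorithm, every one-holed torus contains a null curve.

Let $d$ be nonseparating, and let $a$ be a null curve in a one-holed torus disjoint from $d$. A band sum $d'$ of $d$ and $a$ satisfies $\vec d'=\vec d\,\vec a\,z^{\pm1}$, for suitable base paths and orientations. By the Poincaré–Hopf formula, the sign is determined by the side of $d$ from which the band leaves, and both signs occur. Thus repeated band sums turn $d$ into a null curve, and $\vec d\equiv z^{w(\vec d)}$ modulo the lifts of null curves. Since nonseparating simple loops generate $\pi_1(V)$, this proves (1).

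For (2) and (3), choose each new curve so that the complement of all the curves is connected. Then correct it by band sums in this complement, which has positive genus. ∎

Let $\alpha$ be a nonseparating curve with a chosen side. Let $\alpha^+$ and $\alpha^-$ be the corresponding boundary components of $\Sigma-\alpha$. Cap $\alpha^+$ with a disc, and let $P_\alpha$ be the fundamental group of the unit tangent bundle of the capped surface, based at the disc. It is a quotient of $\pi_1(U(\Sigma-\alpha))$. Pushing the disc defines a homomorphism $\operatorname{push}:P_\alpha\to\mathcal M$ with the following standard properties [FM, §4.2].

**(P1)** We have $\operatorname{push}(z)=T_\alpha^{\pm1}$. If $t$ is an arc from $\alpha^+$ to a curve $c$, and $c'$ is the band sum of $c$ and $\alpha$ along $t$, then $\operatorname{push}(t\vec c\,t^{-1})=(T_cT_{c'}^{-1})^{\pm1}$.

**(P2)** For $f\in\mathcal M$, the element $f\operatorname{push}(\gamma)f^{-1}$ is the push of $f(\alpha)$ along $f(\gamma)$.

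**(P3)** Let $V\subset\Sigma-\alpha$ be connected, with $\alpha^+\subset\partial V$. The pushes along loops in $V$ act transitively on the arcs in $V$ from a given point of another boundary component to a given point of $\alpha^+$.

We call $\alpha$ *neutral* for a normal subgroup $K$ of $\Pi$ if the map $\pi_1(U(\Sigma-\alpha))\to\Pi/K$ factors through a homomorphism $\rho_\alpha:P_\alpha\to\Pi/K$. A push is isotopic to the identity in the capped surface, by an isotopy that drags the disc along the loop. This gives the last property.

**(P4)** If $\alpha$ is neutral for $K$, then, modulo $K$, $\operatorname{push}(\gamma)$ changes a path by inserting $\rho_\alpha(\gamma)^{\pm1}$ at each crossing with $\alpha$. In particular $\operatorname{push}(\ker\rho_\alpha)\le\mathcal M(K)$.

## 2. Counting with fans

In this section $k\ge100$, and $H$ is a subgroup of $\mathcal M$ of index $m\le k^{k/10}$. We set $X=\mathcal M/H$ and denote its base point by $x$.

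A *fan* is a graph $F$ in the interior of $\Sigma$ with two vertices, joined by edges $e_1,\dots,e_r$ that occur in this counterclockwise order around *both* vertices. Deleting an edge $e$ leaves a fan $F-e$. We write $\mathcal M(F)$ for the group supported in a thin regular neighbourhood of $F$.

An edge $e$ is *movable at* $y\in X$ if $y$ is fixed by an element $T_bu$, where $u\in\mathcal M(F-e)$ and $b$ is a curve in the neighbourhood of $F$ that runs exactly once along $e$.

**Lemma 2.1.** *Let $F$ have $r\ge2$ edges and let $y\in X$. Then*
$$\sum_{e\text{ not movable at }y}|\mathcal M(F-e)\,y|\ \le\ |\mathcal M(F)\,y| .$$

**Proof.** Let $c_i=e_i\cup e_{i+1}$. The cyclic orders at the two vertices agree, so $c_i$ can be drawn to meet $F-e_i$ in a single point of $e_{i+1}$. Hence one of $T_{c_i}^{\pm1}$, which we call $\sigma_i$, carries $F-e_i$ to $F-e_{i+1}$ up to isotopy.

Set $t_j=\sigma_{r-1}\cdots\sigma_j$, with $t_r=1$. Then $t_j$ carries $F-e_j$ to $F-e_r$. So $O_j=t_j\mathcal M(F-e_j)y$ is an orbit of $\mathcal M(F-e_r)$ inside $\mathcal M(F)y$. It suffices to show that $e_j$ is movable if $O_j=O_l$ for some $l>j$.

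In that case $t_l^{-1}t_ju$ fixes $y$ for some $u\in\mathcal M(F-e_j)$. We have $t_l^{-1}t_j=v\sigma_j$, where $v=\sigma_{l-1}\cdots\sigma_{j+1}\in\mathcal M(F-e_j)$. Thus $y$ is fixed by $T_b^{\pm1}u'$, where $u'=vu$ and $b=v(c_j)$ runs once along $e_j$. If the sign is negative, we use the inverse $T_{u'^{-1}(b)}u'^{-1}$. ∎

**Corollary 2.2.** *Let $s_1,\dots,s_k$ be disjoint arcs in the interior of $\Sigma$, and let $Z$ be a finite union of curves and arcs that avoids their endpoints. Assume that the complement of $Z\cup s_1\cup\dots\cup s_k$ is connected and of genus at least $2k$. Then there is a fan with edges $e_j\supset s_j$ that meets $Z$ only along the $s_j$, and one of its edges is movable at $x$.*

**Proof.** Place the two vertices in the complement, and draw the $2k$ missing pieces of edges one at a time. Each can be drawn with the required ends so that the complement stays connected, and each lowers the genus by at most one.

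Suppose that no edge of the resulting fan $F$ is movable at $x$. The same is then true of every fan obtained by deleting edges. By Lemma 2.1 and induction, $|\mathcal M(F)x|\ge k!>m$, a contradiction. ∎

A *triple* is a chain $(a,b,c)$ in a block of genus 2, with $a\cup c$ nonseparating, such that $T_ax=T_bx=T_cx$. This point of $X$ is the *value* of the triple.

**Lemma 2.3.** *Every connected subsurface $V$ of genus at least $6k$ contains a triple, together with its block.*

**Proof.** All averages are over $y$ in the orbit $O=\mathcal M(V)x$. The fans in $V$ with $r$ numbered edges and connected complement are all equivalent under $\mathcal M(V)$. So the average $\eta(r)$ of $\log|\mathcal M(F)y|$, for such a fan $F$, depends only on $r$. Since $0\le\eta\le\log m$, there is an $r$ with $k<r\le2k$ and
$$\eta(r)-\eta(r-1)\le\tfrac1k\log m\le\tfrac1{10}\log k .$$

Fix $F$ with $r$ edges, and set $q_j(y)=|\mathcal M(F-e_j)y|/|\mathcal M(F)y|\le1$. Let $B_j\subset O$ be the set of points at which $e_j$ is not movable. By Lemma 2.1 there is a $j$ for which the average of $1_{B_j}q_j$ is at most $1/r$. So the points of $B_j$ with $q_j\ge k^{-1/2}$ form a proportion at most $k^{-1/2}\le\frac1{10}$ of $O$. The average of $-\log q_j$ is $\eta(r)-\eta(r-1)$, so the points with $q_j<k^{-1/2}$ form a proportion at most $\frac15$. Hence $|B_j|\le\frac3{10}|O|$.

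Now take three fans $F^0,F^1,F^2$ with $r$ edges each. Let the $j$-th edges of $F^1$ and $F^2$ each cross the $j$-th edge of $F^0$ once, with no other intersections. Their union has first Betti number $3(r-1)<6k$, so it can be placed in $V$ with connected complement. Since $\frac9{10}<1$, there is a $y\in O$ at which all three $j$-th edges are movable. Let $f_i=T_{b_i}u_i$ be the corresponding elements fixing $y$.

The curves $(b_1,b_0,b_2)$ form a chain. Each runs once along its own edge, so the chain has connected complement and lies in a block of genus 2 in $V$. For $i=1,2$, the element $u_i$ commutes with $f_0$, and $u_0$ commutes with $T_{b_i}$. Therefore, by (1.1),
$$f_if_0f_i^{-1}f_0^{-1}=T_{b_i}T_{b_0}T_{b_i}^{-1}T_{b_0}^{-1}=T_{b_0}^{-1}T_{b_i}.$$
So $T_{b_1}y=T_{b_0}y=T_{b_2}y$. Write $y=\varphi x$ with $\varphi\in\mathcal M(V)$. Then $\varphi^{-1}(b_1,b_0,b_2)$ is a triple. ∎

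# Part II. From a subgroup to a cover

*In Sections 3 to 6, the data $k,g,n,H,m$ are as in Theorem 0.2, and $h=40k$.*

## 3. Admissible curves

A *family* is a set of triples lying in pairwise disjoint blocks of genus 2.

**Lemma 3.1.** *If a family of $2k$ triples is divided into $k$ pairs, then the two triples of some pair have the same value.*

**Proof.** Let the pairs be $(a_j,b_j,c_j)$ and $(a_j',b_j',c_j')$, and let $Z$ be the union of all the $a_j,c_j,a_j',c_j'$. Choose disjoint arcs $s_j$ that cross $a_j$ and $a_j'$ once each and otherwise miss $Z$. Corollary 2.2 gives an index $j$ and an element $f=T_du\in H$. Here $d$ meets $a_j$ and $a_j'$ once and misses $c_j$ and $c_j'$, while $u$ fixes these four curves.

Write $a=a_j$ and $c=c_j$. The group $H$ contains $T_c^{-1}T_a$, and hence
$$f\,T_c^{-1}T_a\,f^{-1}=T_c^{-1}T_a^{-1}T_dT_a .$$
Conjugating by $T_c^{-1}T_a$, we get $T_c^{-1}T_d\in H$. So $T_dx=T_{c_j}x$, and in the same way $T_dx=T_{c_j'}x$. ∎

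**Proposition 3.2.** *There is a $\tau\in\mathcal M$ normalizing $H$ such that the set $A$ of nonseparating curves $c$ with $T_c\in\tau H$ has the following properties.*

1. *$A$ is invariant under $H$, and under $T_c^{\pm1}$ for $c\in A$.*
2. *If $a\in A$ meets $b$ once, and $T_b(a)$ or $T_b^{-1}(a)$ lies in $A$, then $b\in A$.*
3. *For $\ell\ge k$, every connected subsurface of genus at least $10k+2\ell$ contains a family of $\ell$ triples whose curves lie in $A$.*

**Proof.** By repeated use of Lemma 2.3, a subsurface as in (3) contains a family of $\ell+2k$ triples. A maximal set of disjoint pairs with different values has fewer than $k$ members, by Lemma 3.1. So at least $\ell$ of the triples have a common value.

Consider the families of $k$ triples with a common value. Each lies in a block of genus $2k$, and every block of genus $h$ contains one. Two of them lying in disjoint blocks have the same value, by Lemma 3.1. By Lemma 1.1, they all have the same value $y$.

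An element $f\in H$ takes such a family to one of value $fy$, so $H$ fixes $y$. Choose $\tau$ with $\tau x=y$. Then $H\le\tau H\tau^{-1}$, and equality holds because the indices agree. Now $T_c\in\tau H$ means $T_cx=y$, which gives (3). The coset $\tau H$ is invariant under conjugation by $H$ and by its own elements, which gives (1). Finally, (2) follows from (1) and (1.1). ∎

We call the curves in $A$ *admissible*. For $c,d\in A$, the twist $T_c$ normalizes $H$, and $T_cT_d^{-1}\in H$.

Given a nonseparating curve $\alpha$ with a chosen side, set $H_\alpha=\operatorname{push}^{-1}(H)\le P_\alpha$. Let $c$ be a curve in $\Sigma-\alpha$, and let $t$ be a path in $\Sigma-\alpha$ from $\alpha^+$ to $c$. We say that $(c,t)$ is *good for $\alpha$* if $t\vec c\,t^{-1}\in H_\alpha$.

The regular neighbourhood of a chain of even length is a block. We always give it the unique framing in which the curves of the chain are null.

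**Lemma 3.3.** *Let $(c,t)$ be good for $\alpha$.*

1. *Suppose that $b\in A$ misses $\alpha$ and $t$, and meets $c$ once. Then $(b,t')$ is good, where $t'$ is $t$ followed by an arc of $c$ ending at $b\cap c$.*
2. *Suppose that $c$ belongs to a chain of admissible curves of even length in $\Sigma-\alpha$, with neighbourhood $S$, and that $t$ misses the other curves of the chain. Then $tL_St^{-1}\le H_\alpha$.*
3. *Suppose that $c$ is nonseparating, that $t$ is an arc meeting $c$ only at its end, and that some $\beta\in A$ meets $\alpha$ once and misses $c\cup t$. Then $c\in A$.*

**Proof.** (1) The twist $T_b$ normalizes $H$, so it preserves $H_\alpha$ by (P2). For a suitable orientation of $c$, it sends $t\vec c\,t^{-1}$ to $(t'\vec b\,t'^{-1})^{\pm1}\,t\vec c\,t^{-1}$.

(2) Apply (1) along the chain in both directions. The loops obtained generate $tL_St^{-1}$.

(3) Let $c'$ be the band sum of $c$ and $\alpha$ along $t$. It meets $\beta$ once, and $T_cT_{c'}^{-1}\in H$ by (P1). So $T_{c'}^{-1}(\beta)=T_cT_{c'}^{-1}(\beta)$ is admissible. By Proposition 3.2(2) we have $c'\in A$, and then $T_c\in HT_{c'}=\tau H$. ∎

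The next lemma transfers goodness between curves that are far apart.

**Lemma 3.4.** *Let $\alpha_1,\dots,\alpha_k$ be curves with chosen sides, either all equal or all distinct, and let $c_j,c_j'\in A$ for $1\le j\le k$. Assume that these curves are disjoint and that their union is nonseparating. Let $t_j$ be an arc from $\alpha_j^+$ to $c_j$, and let $s_j$ be an arc from the other side of $c_j$ to $c_j'$. Assume that the arcs are disjoint, that their interiors miss the curves, and that each $(c_j,t_j)$ is good for $\alpha_j$. Then $(c_j',t_js_j)$ is good for $\alpha_j$ for some $j$.*

Here $t_j$ and $s_j$ are joined by a short arc of $c_j$.

**Proof.** Cut $\Sigma$ along the curves. The arcs form a forest on the set of boundary components, so cutting along them too leaves a connected surface, of genus at least $g-3k$. Extend $s_j$ slightly across $c_j$ and $c_j'$. Apply Corollary 2.2, with $Z$ the union of the curves and the $t_j$.

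We obtain an index $j$ and an element $f=T_bu\in H$ with $f(c_j)=T_b(c_j)$. The curve $b$ contains $s_j$, meets $c_j$ and $c_j'$ once each, and misses $\alpha_j\cup t_j$. It is admissible by Proposition 3.2(2). Now apply Lemma 3.3(1) twice, first from $c_j$ to $b$, and then along $s_j$ from $b$ to $c_j'$. ∎

## 4. Admissible blocks

An *admissible block* is a framed block of genus $2k$ all of whose null curves are admissible.

**Proposition 4.1.** *Every connected subsurface $V$ of genus at least $h$ contains an admissible block.*

**Proof.** By Proposition 3.2(3), $V$ contains $12k$ disjoint one-holed tori, each a neighbourhood of two admissible curves meeting once. Call $4k$ of them $Z_1,\dots,Z_{4k}$. Join the others in pairs to form disjoint blocks $Y_1,\dots,Y_{4k}$ of genus 2.

In $Y_i$, let $c_i$ be one of the curves of the first torus, and let $c_i^*,\beta_i$ be the curves of the second. Let $\alpha_i$ be a band sum of $c_i$ and $c_i^*$ along an arc that misses $\beta_i$, with $\alpha_i^+$ facing the pair of pants bounded by $\alpha_i,c_i,c_i^*$. Then $\beta_i$ meets $\alpha_i$ once. Let $t_i$ be an arc in the pair of pants from $\alpha_i^+$ to $c_i$ that misses $\beta_i$. By (P1), $(c_i,t_i)$ is good for $\alpha_i$.

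Attach $Y_1,\dots,Y_{4k},Z_1,\dots,Z_{4k}$, in this cyclic order, to a disc $D\subset V$ by disjoint bands. In $Y_i$, fix an arc from the outer side of $c_i$ to the band, missing $\alpha_i$ and $\beta_i$. In $Z_l$, fix an arc from the band to one of the two curves, say $a_l$, missing the other. Joining these two arcs through the bands and $D$ gives an arc $s_{il}$ from $c_i$ to $a_l$.

Call $(i,l)$ *bad* if $(a_l,t_is_{il})$ is not good for $\alpha_i$. The arcs $s_{il}$ with a given value of $i+l$ can be drawn disjointly. By Lemma 3.4, fewer than $k$ of the corresponding pairs are bad. So there are fewer than $8k^2$ bad pairs in all, and some $i$ belongs to fewer than $2k$ of them.

Fix this $i$, and choose $2k$ indices $l$ for which $(i,l)$ is not bad. Let $S$ be the union of $D$, these $Z_l$, and their bands. Frame $S$ so that the $4k$ given curves in it are null. Let $t$ be the arc that follows $t_i$, crosses $c_i$, and continues through the band of $Y_i$ to $\partial S$. Lemma 3.3(2), applied to each $Z_l$, gives $tL_St^{-1}\le H_{\alpha_i}$.

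Thus, if $c$ is a null curve of $S$ and $t$ is prolonged in $S$ to an arc ending on $c$, the resulting pair is good. Since $\beta_i$ misses $S\cup t$, Lemma 3.3(3) shows that $c\in A$. ∎

A *long chain* is a chain of $2k$ admissible curves. We identify it with its framed neighbourhood. By Proposition 4.1 and Lemma 1.2, every block of genus $h$ contains a long chain. A long chain $S$ in $\Sigma-\alpha$, with a tether $\varepsilon$ from $\alpha^+$, is *good* if $\varepsilon L_S\varepsilon^{-1}\le H_\alpha$.

Let $C_\alpha$ be the largest normal subgroup of $P_\alpha$ contained in $H_\alpha$. It has finite index in $P_\alpha$.

**Proposition 4.2.** *Suppose that some tethered long chain in $\Sigma-\alpha$ is good. Then $\vec c\in C_\alpha$ for every curve $c$ of every long chain in $\Sigma-\alpha$.*

**Proof.** We proceed in two steps.

**Claim 1.** *Every tethered long chain in $\Sigma-\alpha$ is good.*

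By Lemma 1.1 it suffices to treat a tethered long chain $(S',\varepsilon')$ that is disjoint from a good one $(S,\varepsilon)$. Let $c_1,\dots,c_k$ and $c_1',\dots,c_k'$ be the odd-numbered curves of the two chains.

Take $2k$ strands parallel to $\varepsilon$. Let the $k$ strands farther from $\varepsilon'$ start on $\alpha^+$. Let the other $k$ turn near $\alpha^+$ and run parallel to $\varepsilon'$ into $S'$. The complement of the chain in $S'$ is a collar. So these strands can be led disjointly to the curves $c_j'$, suitably renumbered, without otherwise meeting the chain. At the other end, $S$ cut along the $c_j$ is connected. So we can join the first $k$ strands to one side of the $c_j$, and the last $k$ to the other side, by disjoint arcs in $S$.

This gives arcs $t_j$ and $s_j$ as in Lemma 3.4, and each $(c_j,t_j)$ is good because $(S,\varepsilon)$ is. Hence some $(c_j',t_js_j)$ is good. By Lemma 3.3(2), the conjugate of $L_{S'}$ by $t_js_j$ lies in $H_\alpha$. This conjugate is $\gamma\varepsilon'L_{S'}\varepsilon'^{-1}\gamma^{-1}$ for some $\gamma\in\varepsilon L_S\varepsilon^{-1}\le H_\alpha$. So $(S',\varepsilon')$ is good.

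**Claim 2.** *Every push of $\alpha$ takes long chains in $\Sigma-\alpha$ to long chains.*

Given a tethered long chain $(S,\varepsilon)$, let $\Omega(S,\varepsilon)$ consist of the pushes along elements of $\varepsilon L_S\varepsilon^{-1}$ and the pushes along loops that miss $S$, including the powers of $z$. This set is symmetric and generates $\operatorname{push}(P_\alpha)$. Its elements of the first kind lie in $H$ by Claim 1, and the others fix $S$. So each of them takes $S$ to a long chain.

Suppose that $\varphi$ is a push and that $\varphi(S)$ is a long chain. By (P2), $\Omega(\varphi(S,\varepsilon))=\varphi\,\Omega(S,\varepsilon)\varphi^{-1}$. Hence $\varphi\omega(S)=(\varphi\omega\varphi^{-1})\varphi(S)$ is a long chain for every $\omega\in\Omega(S,\varepsilon)$. The claim follows by induction on word length.

By the two claims, $\varphi(S,\varepsilon)$ is good for every push $\varphi$. By (P2), this says that every conjugate of $\varepsilon L_S\varepsilon^{-1}$ in $P_\alpha$ lies in $H_\alpha$. ∎

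## 5. Construction of the cover

A *marked block* is an admissible block $S$ together with a nonseparating curve $\alpha\subset S$, with a chosen side, such that the framing of $S-\alpha$ extends over the disc capping $\alpha^+$. Every admissible block can be marked. Indeed, take for $\alpha$ a band sum of two disjoint null curves with nonseparating union, and let $\alpha^+$ face the pair of pants.

Let $(S,\alpha)$ be a marked block. By Lemma 1.2, $S-\alpha$ contains a long chain of null curves. Join $\alpha^+$ to its first curve $c$ by an arc $t$ in $S-\alpha$ that misses the other curves. The band sum of $c$ and $\alpha$ along $t$ becomes isotopic to $c$ after capping, so it is also null. By (P1) and Lemma 3.3(2), this tethered long chain is good. Proposition 4.2 now gives

$$\vec c\in C_\alpha\quad\text{for every curve $c$ of a long chain in }\Sigma-\alpha.\tag{5.1}$$

By Lemma 1.2(1) and (2), it follows that $L_{S-\alpha}$ maps into $C_\alpha$. So does $L_{S'}$, for every admissible block $S'$ disjoint from $\alpha$.

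Let $w$ be the framing of $S$. We define a homomorphism $\rho_S:\Pi\to P_\alpha/C_\alpha$ by van Kampen's theorem. Over the complement of $S$ it is the natural map, and over $S$ it is $\gamma\mapsto z^{w(\gamma)}$. The natural map is also given by this formula over $S-\alpha$. So the two definitions agree over $\partial S$, and $\rho_S$ is the natural map over all of $\Sigma-\alpha$.

Let $K_S=\ker\rho_S$. This is a normal subgroup of finite index in $\Pi$ that contains $L_S$. The curve $\alpha$ is neutral for $K_S$, and $\ker\rho_\alpha=C_\alpha$.

**Lemma 5.1.** *The subgroup $K_S$ does not depend on the marked block.*

**Proof.** By Lemma 1.1 and Proposition 4.1, it suffices to show that $K_S\le K_{S'}$ when $(S,\alpha)$ and $(S',\alpha')$ are disjoint. Both subgroups contain $L_S$ and $L_{S'}$. Modulo the normal closure of these, every element of $\Pi$ is represented by a loop $\gamma$ over the complement of $S\cup S'$. So let $\gamma\in K_S$ be such a loop.

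Join $\gamma$ to $\alpha^+$ by a path that misses $S'$, and let $\varphi$ be the push of $\alpha$ along it. Then $\varphi\in H$, because $\gamma\in C_\alpha$, and $\varphi$ is supported away from $S'$. Choose a null curve $\beta\subset S$ meeting $\alpha$ once. It belongs to a long chain in $S$, and $\varphi$ takes this chain to a long chain in $\Sigma-\alpha'$. By (5.1), the lifts of both $\beta$ and $\varphi(\beta)$ lie in $K_{S'}$.

On the other hand, $\alpha$ is neutral for $K_{S'}$, since $L_S\le K_{S'}$. By (P4), modulo $K_{S'}$ the lift of $\varphi(\beta)$ is obtained from that of $\beta$ by inserting $\gamma^{\pm1}$ once. Hence $\gamma\in K_{S'}$. ∎

We denote this subgroup by $K$.

**Proposition 5.2.** *We have $H\le\mathcal N(K)$, and every nonseparating curve $c$ with $\vec c\in K$ is admissible.*

**Proof.** An element $f\in H$ permutes the marked blocks, and $f(K_S)=K_{f(S)}$ by (P2). This proves the first statement.

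For the second, choose a marked block $(S,\alpha)$ disjoint from $c$, a null curve $\beta\subset S$ meeting $\alpha$ once, and an arc $t$ from $\alpha^+$ to $c$ that misses $\beta$. Then $t\vec c\,t^{-1}\in\ker\rho_\alpha=C_\alpha$, so $(c,t)$ is good. Apply Lemma 3.3(3). ∎

Let $E$ be the group generated by:

- the groups $\operatorname{push}(C_\alpha)$, for all marked blocks $(S,\alpha)$;
- the elements $T_cT_d^{-1}$, where $c$ and $d$ are nonseparating and $\vec c,\vec d\in K$.

Then $E\le H\cap\mathcal M(K)$. By Proposition 5.2, a framed block $S$ of genus $2k$ is admissible exactly when $L_S\le K$. Also $C_\alpha=\ker\rho_\alpha$. So the generating set of $E$ is determined by $K$, and **$E$ is normal in $\mathcal M(K)$.**

## 6. The commutator subgroup

Set $G=\Pi/K$. Our aim is to show that $\mathcal M(K)/E$ is abelian. We will see that it is the image of each of two subgroups with disjoint supports.

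A connected subsurface $V$ is *full* if $\pi_1(UV)$ maps onto $G$. An arc $\delta$ in $V$, with endpoints on $\partial V$ and normal to it, is *free* if $V-\delta$ is connected and full. The *class* of $\delta$ is the congruence class of $\vec\delta$ modulo $K$. For fixed endpoints, the possible classes form a torsor under $G$.

Let $V$ be full, let $p\ne q$ be points of $\partial V$, and let $I\subset\partial V$ be an open interval that ends at $q$ and does not contain $p$. Take a marked block $(S,\alpha)$ in $V$ tethered to $I$, and prolong the tether in $S-\alpha$ to an arc $\varepsilon$ ending on $\alpha^-$. An arc from $p$ to $q$ is *special* for these data if it consists of:

- an arc $\varepsilon'$ in $V-\alpha-\varepsilon$ from $p$ to the point of $\alpha^+$ opposite the end of $\varepsilon$;
- followed by the segment across $\alpha$, and then by $\varepsilon$ and $I$ back to $q$.

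**Lemma 6.1.** *Special arcs are free, and every class contains a special arc. Two special arcs in the same class differ by an element of $E\cap\mathcal M(V)$.*

**Proof.** The surface $V-\alpha-\varepsilon-\varepsilon'$ is connected. Its fundamental group generates $\pi_1(V)$ together with loops around $\alpha^\pm$ and around a null curve meeting $\alpha$ once. These extra loops lift to $K\langle z\rangle$, so this surface is full. Hence special arcs are free, and $V-\alpha-\varepsilon$ is full.

By (P3), the pushes along loops $\gamma$ in $V-\alpha-\varepsilon$ act transitively on the special arcs. By (P4), such a push changes the class by $\rho_\alpha(\gamma)^{\pm1}$, which takes every value in $G$. If the class is unchanged, then $\gamma\in C_\alpha$. ∎

A *cut surface* is a connected subsurface obtained by cutting $\Sigma$ along disjoint arcs with endpoints on $\partial\Sigma$.

**Lemma 6.2.** *Let $V$ be a cut surface of genus at least $3h$, and let $\delta$ be a free arc in $V$ with endpoints $p,q\in\partial\Sigma$. For every $f\in\mathcal M(V)\cap\mathcal M(K)$ there is an $e\in E\cap\mathcal M(V)$ with $e(\delta)=f(\delta)$.*

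**Proof.** Fix an interval $I$ as above. Let $\Delta$ be the set of free arcs from $p$ to $q$ in the class of $\delta$. It contains $f(\delta)$.

**Claim.** *Two arcs of $\Delta$ that miss the same tethered marked block are in the same orbit of $E\cap\mathcal M(V)$.*

By Lemma 6.1 it suffices to move such an arc $\delta'$ to a special arc. The surface $V-\delta'$ is full and contains the tethered block. In it, the point $q$ splits into two points: $q'$, at the end of $I$, and $p'$, on the other side of $\delta'$. A special arc from $p'$ to $q'$ in $V-\delta'$ closes up to a curve $c$ that crosses $\delta'$ once, near $q$. By Lemma 6.1 we can choose its class so that $\vec c\in K$.

One of $T_c^{\pm1}$ turns $\delta'$ into the arc that follows $\delta'$ almost to $q$ and then goes round $c$, crossing $\alpha$ and returning along $\varepsilon$. This arc is special. Let $d$ be a null curve of the block. Then $T_d$ fixes $\delta'$, so $T_c^{\pm1}T_d^{\mp1}\in E\cap\mathcal M(V)$ has the same effect. This proves the claim.

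Choose tethered marked blocks $S_0$ missing $\delta$ and $S_r$ missing $f(\delta)$. By Lemma 1.1, join them by tethered marked blocks $S_0,S_1,\dots,S_r$ with consecutive terms disjoint. Remove $S_i$, $S_{i+1}$ and their tethers from $V$. What remains has genus at least $h$, and it is full because $L_{S_i},L_{S_{i+1}}\le K$. Lemma 6.1, applied there with a smaller interval, gives an arc $\delta_i\in\Delta$ that misses both tethered blocks. By the claim, $\delta,\delta_0,\dots,\delta_{r-1},f(\delta)$ are all in one orbit. ∎

**Corollary 6.3.** *If $R$ is a full cut surface of genus at least $3h$, then $\mathcal M(K)=E\cdot(\mathcal M(K)\cap\mathcal M(R))$.*

**Proof.** Cut along the arcs that define $R$ one at a time. Each is free in the surface cut along the earlier ones, since its complement contains $R$. In the notation of Lemma 6.2, $e^{-1}f$ lies in $\mathcal M(V-\delta)\cap\mathcal M(K)$. ∎

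Set $r=g-h$. Choose disjoint arcs $\delta_1,\dots,\delta_{2r}$ with endpoints on an interval $J\subset\partial\Sigma$ and with connected complement. Arrange them in $r$ consecutive pairs along $J$, the endpoints of $\delta_{2i-1}$ and $\delta_{2i}$ being interleaved. Closing up their lifts by fixed paths over $J$ gives elements $\omega_1,\dots,\omega_{2r}\in\Pi$.

**Lemma 6.4.** *For any $\gamma_1,\dots,\gamma_{2r}\in G$, there is a $\varphi\in\mathcal M$ such that $\varphi(\omega_i)K=\gamma_i$ for all $i$.*

**Proof.** Draw arcs $\delta_1',\dots,\delta_{2r}'$ successively, with the same endpoints as the $\delta_i$. We require $\delta_i'$ to be in the prescribed class and to be free in the surface cut along the earlier arcs. That surface is full and has genus at least $g-r=h$, so such an arc exists by Proposition 4.1 and Lemma 6.1. By change of coordinates, some $\varphi$ takes each $\delta_i$ to $\delta_i'$. ∎

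**Proof of Theorem 0.2.** We know that $H\le\mathcal N(K)$. Let $G_0\le G$ be generated by elements $\gamma_1,\dots,\gamma_k$. Apply Lemma 6.4, letting $\gamma_{k+1},\dots,\gamma_{2r}$ range over $G_0$. The resulting subgroups $\varphi^{-1}(K)$ are pairwise distinct. Indeed, if two coincide, the two surjections $\Pi\to G$ differ by an automorphism of $G$. This automorphism fixes $\gamma_1,\dots,\gamma_k$, and hence fixes $G_0$ pointwise. Therefore
$$|G_0|^{2r-k}\le[\mathcal M:\mathcal N(K)]\le m .$$

If $|G|>k$, then some subgroup $G_0$ of order greater than $k$ is generated by at most $\log_2k+1\le k$ elements. This gives $m>k^k$, which is false. So $|G|\le k$, and we may take $G_0=G$. Since $2r-k=2g-81k$, the inequality of the theorem follows.

Now apply Lemma 6.4 with $\gamma_1,\dots,\gamma_k$ generating $G$, and with $\gamma_{2r-k+1},\dots,\gamma_{2r}$ also generating $G$. Let $R_1$ be a neighbourhood of the first $\lfloor r/2\rfloor$ pairs of arcs $\varphi(\delta_i)$ together with the corresponding part of $J$. Define $R_2$ in the same way from the remaining pairs. These subsurfaces are disjoint and full, and have genus at least $130k>3h$. Each is isotopic to a cut surface, as one sees by cutting its complement into a disc.

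By Corollary 6.3, both $\mathcal M(K)\cap\mathcal M(R_1)$ and $\mathcal M(K)\cap\mathcal M(R_2)$ map onto $\mathcal M(K)/E$. These two groups commute with each other, so $\mathcal M(K)/E$ is abelian. Hence $[\mathcal M(K),\mathcal M(K)]\le E\le H$. ∎

## 7. Subgroups of index less than $(3^{2g}-1)/2$

We use two known abelianizations. Here $n\le1$, and $g$ is in the range of Theorem 0.3.

- The groups $\mathcal O^\pm_{g,n}$ have abelianization $\mathbb Z/4$ (Harer [Ha1, Ha2]).
- The stabilizer in $\mathcal M_{g,n}$ of a nonzero class of $H^1(\Sigma_{g,n};\mathbb F_2)$ has abelianization $\mathbb Z/4$, except when $n=0$ and $g$ is even, where it is $\mathbb Z/2$ (Sato [Sa]).

**Proof of Theorem 0.3.** If $n=0$, we apply what follows to the preimage of the subgroup in $\mathcal M_{g,1}$. So let $n\ge1$, and let $H$ be a proper subgroup of index $m<9^g$.

Set $k=\lfloor g/300\rfloor$. Since $g\ge10^{3000}$, we have $9^g\le k^{k/10}$. Theorem 0.2 gives a subgroup $K$ for which $G=\Pi/K$ satisfies $|G|^{1.73g}\le m$. As $4^{1.73}>9$ and $3^{1.73}>4$, we get $|G|\le3$, and $|G|\le2$ if $m<4^g$. The group $G$ is nontrivial, because $\mathcal M$ is perfect [FM, Chapter 5]. Thus $K$ is the kernel of a nonzero class $\xi\in H^1(U\Sigma;\mathbb F_p)$, with $p=2$ or $3$.

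Let $a$ and $a'$ be disjoint nonseparating curves that cobound a subsurface, possibly together with a component of $\partial\Sigma$. With compatible orientations, $T_aT_{a'}^{-1}$ changes $\xi$ by

$$\pm\big(\xi(\vec a)-\xi(\vec a')\big)\,\langle\,\cdot\,,a\rangle,\tag{7.1}$$

where $\langle\,,\rangle$ is the intersection form. The classes $\langle\,\cdot\,,a\rangle$ span a space of dimension $2g$.

(1) Suppose that $m<2N_g^-$, so that $p=2$. Assume first that $\xi$ does not extend over a disc glued to some boundary component. Take $a$ and $a'$ bounding a pair of pants with that component. The coefficient in (7.1) is the obstruction to extending $\xi$, so it is nonzero, for every class in the orbit of $\xi$. This orbit therefore has at least $2^{2g}>m$ elements, which is impossible.

So $\xi$ comes from the closed surface. If $\xi(z)=0$, its orbit has $2^{2g}-1>m$ elements, which is again impossible. Hence $\xi$ is a spin structure [Jo], and $H$ lies in a conjugate of $\mathcal O^\pm_{g,n}$. A proper subgroup of either of these groups has index at least $2N_g^-$ in $\mathcal M_{g,n}$. The bound is attained by the preimage of a subgroup of index 2 in $O^-_{2g}(\mathbb F_2)$.

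(2) Suppose that $n=1$ and $m<(3^{2g}-1)/2$. We first exclude $p=3$.

If $p=3$ and $\xi(z)=0$, then $\mathcal N(K)$ is the stabilizer of a line in $H^1(\Sigma;\mathbb F_3)$. It has index exactly $(3^{2g}-1)/2>m$.

If $p=3$ and $\xi(z)\ne0$, take $a$ and $a'$ cobounding a subsurface of genus one. By the Poincaré–Hopf formula, the coefficient in (7.1) is $\pm2\xi(z)\ne0$. So the orbit of $\xi$ contains all $3^{2g}$ classes with the same value on $z$. These have distinct kernels, so $m\ge3^{2g}$, a contradiction.

Thus $p=2$, and $\mathcal N(K)=\mathcal M(K)$ is the stabilizer of $\xi$. The nonzero classes form three orbits: the odd spin structures, the even spin structures, and the nonzero classes of $H^1(\Sigma;\mathbb F_2)$. Their sizes are $N_g^-$, $N_g^+$ and $2^{2g}-1$.

So $H$ lies between one of the three corresponding stabilizers and its commutator subgroup. Passing to the quotient, the same holds for $n=0$. Conversely, every subgroup of one of the cyclic abelianizations above gives such an $H$. This yields exactly the listed indices. They are pairwise distinct, and each determines $H$ up to conjugation. Finally, the stabilizer of a line in $H^1(\Sigma_{g,n};\mathbb F_3)$ has index $(3^{2g}-1)/2$. ∎

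## References

[BGP] A. J. Berrick, V. Gebhardt, L. Paris, *Finite index subgroups of mapping class groups*, Proc. London Math. Soc. 108 (2014); arXiv:1105.2468.

[Bo] A. Bochert, *Ueber die Zahl der verschiedenen Werthe, die eine Function gegebener Buchstaben durch Vertauschung derselben erlangen kann*, Math. Ann. 33 (1889).

[CS] A. Calderon, N. Salter, *Framed mapping class groups and the monodromy of strata of abelian differentials*, J. Eur. Math. Soc. 25 (2023).

[DM] J. D. Dixon, B. Mortimer, *Permutation groups*, Graduate Texts in Mathematics 163, Springer, 1996.

[DT] N. M. Dunfield, W. P. Thurston, *Finite covers of random 3-manifolds*, Invent. Math. 166 (2006).

[FM] B. Farb, D. Margalit, *A primer on mapping class groups*, Princeton University Press, 2012.

[Gr] E. K. Grossman, *On the residual finiteness of certain mapping class groups*, J. London Math. Soc. 9 (1974/75).

[Ha1] J. L. Harer, *Stability of the homology of the moduli spaces of Riemann surfaces with spin structure*, Math. Ann. 287 (1990).

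[Ha2] J. L. Harer, *The rational Picard group of the moduli space of Riemann surfaces with spin structure*, Contemp. Math. 150 (1993).

[HJ] S. P. Humphries, D. Johnson, *A generalization of winding number functions on surfaces*, Proc. London Math. Soc. 58 (1989).

[HVW] O. Harr, M. Vistrup, N. Wahl, *Disordered arcs and Harer stability*, Higher Structures 8 (2024).

[Iv] N. V. Ivanov, *Fifteen problems about the mapping class groups*, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006.

[Jo] D. Johnson, *Spin structures and quadratic forms on surfaces*, J. London Math. Soc. 22 (1980).

[Ko] S. Kolay, *Smallest non-cyclic quotients of braid and mapping class groups*, arXiv:2110.02162.

[KP] D. Kielak, E. Pierro, *On the smallest non-trivial quotients of mapping class groups*, Groups Geom. Dyn. 14 (2020).

[Pa] L. Paris, *Small index subgroups of the mapping class group*, J. Group Theory 13 (2010).

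[Pu] A. Putman, *Partial Torelli groups and homological stability*, Algebr. Geom. Topol. 23 (2023); arXiv:1901.06624.

[Sa] M. Sato, *The abelianization of a symmetric mapping class group*, Math. Proc. Cambridge Philos. Soc. 147 (2009).

[Zh] X. Zhong, *Abelianization of symmetric mapping class groups*, arXiv:2607.24271.
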